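\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[arrow,matrix]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mb}{\overline{MT}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ev}{\mathrm{ev}}
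\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\title{The stable moduli space of holomorphic curves\\ in a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the stable homology of the moduli spaces of holomorphic curves in an arbitrary connected complex projective variety $Y$. The moduli spaces are Kontsevich's spaces of stable maps with an angle recorded at each node, and stabilization sends genus and degree to infinity. The stable integral homology is that of an infinite loop space: the homotopy fiber product of $\Omega^\infty(MTSO(2)\wedge Y_+)$ and Lawson's space of algebraic $1$-cycles, over the space of topological $2$-cycles. For a point this is the Madsen--Weiss theorem. In general it says exactly when the purely topological answer proposed by Ayala is correct for these spaces, and it determines all universal relations among their tautological classes.
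\end{abstract}

\section{Introduction}

\subsection{Context}

Madsen and Weiss \cite{MW} proved that the moduli space of curves of large genus has the homology of a component of $\Omega^\infty MTSO(2)$. For surfaces with a \emph{continuous} map to a connected space $Y$ the answer is $\Omega^\infty(MTSO(2)\wedge Y_+)$. This is due to Cohen and Madsen \cite{CM} when $Y$ is simply connected, and to Galatius and Randal-Williams \cite{GRW} in general, after group completion.

Gromov--Witten theory asks for the same calculation with \emph{holomorphic} maps. This question is the leading application in Ayala's study of geometric cobordism categories \cite{Aya}. Guided by Segal's theorem on rational functions \cite{Seg}, he expected the same infinite loop space to approximate the moduli spaces of closed holomorphic curves of large genus and degree. The case of projective space is taken up in \cite{Aya2}, whose current version reports a gap.

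A general target presents two difficulties. First, its curves are obstructed. No theorem of Segal's type is available, and a curve with a handle attached may have no smoothing, so the spaces of smooth curves do not even come with stabilization maps. As is usual in Gromov--Witten theory, we therefore admit nodal curves. We record a gluing angle at each node, following Kimura, Stasheff and Voronov \cite{KSV}, so that the domains still form a surface bundle. Second, Hodge theory restricts the homology classes which a family of curves can sweep out. Restrictions of this kind are measured by Lawson homology \cite{Law,Fri}. We show that Lawson homology accounts for the entire stable difference between holomorphic and continuous maps.

The closest earlier result for general targets concerns connected components. Koll\'ar and Tian \cite{KT} proved that maps of nodal curves to a smooth projective variety which have algebraically equivalent cycles become deformation equivalent once a common curve is attached.

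\subsection{Statements of results}

Let $Y$ be a connected complex projective variety with base point $y_0$. It may be singular or reducible, and its fundamental group is unrestricted. A \emph{decorated stable map} is a stable map with a real tangent direction at each marked point and a gluing angle at each node. Let $\cS(Y)$ be the space of decorated stable maps to $Y$, of all genera and degrees, with one marked point, sent to $y_0$. Joining two maps by a contracted sphere gives a homotopy commutative product on $\cS(Y)$. The \emph{stable homology} is obtained by inverting multiplication by the elements of $\pi_0=\pi_0\cS(Y)$.

Let $\cZ_1(Y)$ be the topological group of algebraic $1$-cycles. Its homotopy groups are the Lawson homology groups $L_1H_{k+2}(Y)=\pi_k\cZ_1(Y)$. Define an infinite loop space $\cP(Y)$ by the homotopy pullback square
\[
\xymatrix{
\cP(Y)\ar[r]\ar[d] & \Omega^\infty(MTSO(2)\wedge Y_+)\ar[d]\\
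\cZ_1(Y)\ar[r] & \Omega^{\infty+2}(H\Z\wedge Y_+).
}
\]
The right map is the Thom class. The bottom map induces the cycle map $L_1H_n(Y)\to H_n(Y)$.

\begin{theorem}[Main Theorem]\label{thm:main}
For every connected projective variety $Y$, the cycle of a stable map and the Pontryagin--Thom construction define a map $\cS(Y)\to\cP(Y)$ which induces an isomorphism
\[
H_*(\cS(Y);\Z)[\pi_0^{-1}]\xrightarrow{\ \cong\ }H_*(\cP(Y);\Z).
\]
\end{theorem}

Choose a sequence in $\cS(Y)$ which visits each component infinitely often, and let $\cS_\infty(Y)$ be a component of the telescope of the corresponding multiplication maps. This is the \emph{stable moduli space of holomorphic curves in $Y$}. The theorem says that it has the homology of a component of $\cP(Y)$.

For a surface bundle $\pi$ with vertical Euler class $e$ and a map $f$ from its total space to $Y$, the \emph{tautological classes} are
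\[
\kappa_i(y)=\pi_!(e^{i+1}f^*y),\qquad i\ge-1,\quad y\in H^*(Y;\Q).
\]
We consider only those of positive degree, and regard them as linear in $y$.

\begin{cor}\label{cor:main}
Let $Y$ be a connected projective variety.
\begin{enumerate}
\item $H_*(\cS_\infty(Y);\Q)$ is the free graded-commutative algebra whose space of generators in degree $k\ge1$ is
\[
(L_1H_{k+2}(Y)\otimes\Q)\ \oplus\ \bigoplus_{i\ge0}H_{k-2i}(Y;\Q).
\]
\item A polynomial in tautological classes vanishes on $\cS(Y)$, in all genera and degrees, if and only if it lies in the ideal generated by the $\kappa_{-1}(y)$ for which $y\in H^n(Y;\Q)$, $n\ge3$, annihilates the image of $L_1H_n(Y)$.
\item The map $\cS_\infty(Y)\to\Omega^\infty_0(MTSO(2)\wedge Y_+)$ is a homology isomorphism if and only if $L_1H_n(Y)\to H_n(Y)$ is an isomorphism for all $n\ge3$. The same holds with rational coefficients.
\item The group completion of $\pi_0\cS(Y)$ is $\Z\times L_1H_2(Y)$, by genus and cycle.
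\end{enumerate}
\end{cor}

\begin{remark}
Suppose $Y$ is smooth. On the open set of maps $u:(C,x)\to Y$ with $H^1(C,u^*T_Y(-x))=0$, the space $\cS(Y)$ is a manifold with corners whose interior consists of the smooth curves. There the nodal curves leave the homotopy type unchanged. We do not compute the homology of the smooth locus where it is obstructed, and we do not claim a range in which the stable homology is attained.
\end{remark}

\subsection{Some examples and interpretation}

\subsubsection*{Example 1: targets with the topological answer}

The criterion in (3) holds integrally for projective spaces and flag varieties \cite{Law,LF}, for curves, and for all smooth projective surfaces \cite{Fri}, including those of general type. It holds rationally for every smooth rationally connected variety, by decomposition of the diagonal; see \cite[(1)]{HW}. For these targets the stable homology is the one Ayala predicted.

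\subsubsection*{Example 2: holomorphic forms}

For smooth $Y$, the image of $L_1H_n(Y)$ is carried by subvarieties of dimension less than $n$ \cite[\S7]{FM}. It is therefore annihilated by holomorphic $n$-forms. The topological answer thus fails whenever $H^{n,0}(Y)\neq0$ for some $n\ge3$, for instance for Calabi--Yau threefolds. The discrepancy can be large. For each $k$, Hu \cite{Hu} gives smooth varieties with $L_1H_{k+2}\otimes\Q$ of infinite dimension. For $k\geq 1$ the $k$th stable homology group of such a target has infinite rank.

\subsubsection*{Example 3: algebraic equivalence}

The group $L_1H_2(Y)$ consists of $1$-cycles modulo algebraic equivalence \cite{Fri}. So (4) is a version of the theorem of Koll\'ar and Tian over $\mathbb C$, valid also for singular targets. The main theorem extends it from components to all of homology.

\subsection{Strategy and organization}

In \S\ref{sec:maps} and \S\ref{sec:comparison} we define the moduli spaces and factor the comparison map as $\cS\to\cT\to\cP$ over the Chow variety. The fiber of $\cT$ over a cycle with support $X$ is a union of components of $\Omega^\infty(MTSO(2)\wedge X_+)$.

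In \S\ref{sec:curves} we prove the theorem when the target is a curve, with arbitrary singularities. We cut the curve along several grids, apply the Madsen--Weiss theorem in each cell, and reassemble by a dual Blakers--Massey argument.

In \S\ref{sec:proof} we pass to a general target. The case of curves says that each fiber of $\cS\to\cT$ can be repaired by attaching a curve, but that curve depends on the fiber. The main step is to show that fixed curves suffice. Separately, attaching many moving curves makes the supports approximate $Y$, which compares $\cT$ with $\cP$. The corollary is deduced in \S\ref{sec:interpretations}.

The reduction to targets of dimension one and the use of sliding auxiliary curves have counterparts on $\pi_0$ in \cite{KT}. The relation between covers of a disc and moduli of curves is classical, and is developed by Bianchi \cite{Bia}. Lemma~\ref{lem:cube} is a homological case of a theorem of Goodwillie \cite{Goo}. No result of \cite{Aya,Aya2} is used.

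\subsection{Conventions}

Varieties are reduced and carry the analytic topology. We use triangulation, Hardt triviality and semi-algebraic choice \cite{BCR}, as well as proper base change, the projection formula and the K\"unneth formula for sheaves \cite{KS}. Diagrams of spaces commute up to coherent homotopy, and $\times^h$ is the homotopy fiber product. We abbreviate $MTSO(2)$ to $MT$. Since the main theorem for a point is that of Madsen and Weiss, we assume $\dim Y>0$. Then any finitely many points and curves of $Y$ lie on a connected curve through $y_0$.

\section{Decorated stable maps}\label{sec:maps}

\subsection{Definition}

\begin{defi}
A \emph{decoration} of a stable map $u:(C,x_1,\dots,x_n)\to Y$ consists of a ray in each line $T_{x_i}C$ and, for each node, a ray in the tensor product of the tangent lines to its two branches.
\end{defi}

On an \'etale chart $U$ of Kontsevich's stack the nodes have equations $z_iw_i=t_i$. The decorations of the nodes are parametrized by
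\[
\{(p,\lambda)\in U\times(S^1)^l\mid t_i(p)=|t_i(p)|\lambda_i\text{ for all }i\},
\]
and those of the marked points by a torus bundle over this set. These charts give a topology and a semi-algebraic structure.

We always have $n\ge1$, so there are no automorphisms. Indeed, an automorphism has finite order. If it fixes a point and a tangent ray, it is the identity on that component. The decorations of the nodes then force it to be the identity on the adjacent components, and so on. Thus in each genus and degree we obtain a compact semi-algebraic set.

The following standard properties come from the corresponding ones for the real oriented blow-up of the deformation space of a nodal curve \cite{KSV}, \cite[Ch.~X, \S9]{ACG}.

\begin{enumerate}
\item[(D1)] The map $\rho$ to Kontsevich's projective coarse moduli space has connected fibers, which are finite quotients of tori. It is a fiber bundle over each stratum of an algebraic stratification.
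\item[(D2)] Gluing two marked points with the same image, and forgetting a marked point, are continuous semi-algebraic operations.
\item[(D3)] Replacing each node by a circle and each marked point by a boundary circle gives a connected oriented surface $\Sigma(u)$. These surfaces form a locally trivial bundle with parametrized boundary. The space of ways to add a marked point is a circle bundle over this surface bundle. Local trivializations can be chosen to be constant on a compact subsurface where the curve does not vary.
\item[(D4)] For the target a point, the moduli space is connected and has the homotopy type of $BDiff_\partial(\Sigma_{g,n})$.
\end{enumerate}

Capping the boundary of $\Sigma(u)$ with discs, on which the map is constant, gives a bundle $E$ of closed oriented surfaces mapping to $Y$.

The product $uv$ on $\cS(Y)$ glues $u$ and $v$ to two marked points of a fixed contracted three-pointed sphere. By (D4) it is homotopy associative and commutative, through homotopies which change only contracted curves over $y_0$.

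\subsection{Two estimates}

For $A'\subset A$, write $A^N\langle A'\rangle$ for the set of $N$-tuples with at least one coordinate in $A'$.

\begin{lem}\label{lem:estimates}
Let all sets below be compact and semi-algebraic, and use any coefficients.
\begin{enumerate}
\item[(a)] If $A$ is connected and $A'\ne\emptyset$, then $H^i(A^N,A^N\langle A'\rangle)=0$ for $i<N$.
\item[(b)] Let $Q_1,\dots,Q_c\subset Q$. If $H^i(Q,\bigcup_{j\in J}Q_j)=0$ for all $i<N$ and $J\neq\emptyset$, then $H^i(Q,\bigcap_jQ_j)=0$ for $i\le N-c$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the K\"unneth formula, since $H_0(A,A')=0$. For (b), put $Q'=\bigcap_{j<c}Q_j$. By induction the cohomology of $Q$ relative to $Q'$, and relative to $Q'\cup Q_c=\bigcap_{j<c}(Q_j\cup Q_c)$, vanishes through degree $N-c+1$. Apply the Mayer--Vietoris sequence.
\end{proof}

\section{The comparison map}\label{sec:comparison}

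\subsection{The Pontryagin--Thom construction}

The lowest homotopy groups of $MT$ are $\pi_{-2}=\Z$, $\pi_{-1}=0$ and $\pi_0=\Z$. Hence the fiber $\Mb$ of the Thom class $MT\to\Sigma^{-2}H\Z$ is connective. For a space $V$ we write the resulting fiber sequence as
\[
\cG(V)\longrightarrow\cT(V)\longrightarrow\cK(V),
\]
where the three terms are $\Omega^\infty(\Mb\wedge V_+)$, $\Omega^\infty(MT\wedge V_+)$ and $\Omega^{\infty+2}(H\Z\wedge V_+)$. If $V$ has the homotopy type of a $2$-complex, then $\cK(V)$ is the discrete set $H_2(V)$. For locally compact $V$, put $\cT^{lf}(V)=\Omega^\infty(MT\wedge V^+)$, using the one-point compactification. This is contravariant for open inclusions.

For a bundle of closed oriented surfaces with a map to $X$, the Pontryagin--Thom collapse gives a map $\alpha$ from the base to $\cT(X)$, natural in all the data \cite{MW,CM}. Topological surface bundles are allowed, since they have a contractible space of smoothings. We use two properties of the collapse.

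\begin{enumerate}
\item[(P1)] \emph{Locality.} If $X$ is compact and $V\subset X$ is open, the composite to $\cT^{lf}(V)$ depends only on the part of the family over $V$, naturally in $V$.
\item[(P2)] \emph{Additivity.} Disjoint unions go to sums. Replacing two parametrized discs mapped to a point $y$ by an annulus mapped to $y$ adds the image $\theta_y$ of a fixed element $\theta\in\cT(pt)$. The homotopy is stationary over $X\setminus\{y\}$.
\end{enumerate}

The element $\theta$ generates $\pi_0MT$. From now on we add $\theta_{y_0}$ to $\alpha$ on spaces of stable maps, so that $\alpha(uv)\simeq\alpha(u)+\alpha(v)$. The image of $\alpha(u)$ in $\pi_0MT=\Z\theta$ is then the genus of $u$. We call this integer the genus of any point of $\cT(V)$.

\begin{theorem}[Harer \cite{Har}, Madsen--Weiss \cite{MW}]\label{thm:MW}
Let $\Sigma$ be a compact connected subsurface of a closed connected oriented surface. Extending diffeomorphisms by the identity and applying $\alpha$ gives a map from $BDiff_\partial(\Sigma)$ to a component of $\Omega^\infty MT$. It is a homology isomorphism in a range of degrees tending to infinity with the genus of $\Sigma$.
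\end{theorem}

\subsection{Families of cycles}

Let $\cC_1(Y)$ be the Chow monoid of effective $1$-cycles, and let $\cC=\cC_1(Y)\times\Z$. Its components are projective varieties. A stable map $u$ has a cycle and a genus, which together give $[u]\in\cC$. On the coarse moduli space this map is continuous and has Zariski closed graph.

A \emph{family} is a semi-algebraic set $B$ with a continuous semi-algebraic map $z=(Z,g):B\to\cC$. Put
\[
X_B=\{(b,y)\in B\times Y\mid y\in|Z_b|\cup\{y_0\}\}.
\]
Over a semi-algebraic $p$-simplex of $B$, the cycles $Z_b$ sweep out a semi-algebraic $(p+2)$-chain of $X_B$. This is compatible with faces and additive in $Z$. Modelling $\cK$ on semi-algebraic chains, we get a natural map $B\to\cK(X_B)$. In particular we get an additive map $\cC_1(Y)\to\cK(Y)$. Its extension to the group completion $\cZ_1(Y)$ is the cycle map \cite{FM,LF}.

To a family associate three spaces:
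\[
\cS_B=B\times_{\cC}\cS(Y),\qquad
\cT_B\subset B\times^h_{\cK(X_B)}\cT(X_B),\qquad
\cP_B\subset B\times^h_{\cK(Y)}\cT(Y).
\]
The last two consist of the components on which the genus equals $g$. When $B$ is a single point $z\in\cC$ we write $X_z,\cS_z,\cT_z,\cP_z$. Thus $\cT_z$ is a nonempty union of components of $\cT(X_z)$, and is a single component if $X_z$ is connected.

\begin{lem}\label{lem:natural}
There are maps $\cS_B\to\cT_B\to\cP_B$, natural in the family. A continuous semi-algebraic map $\Gamma:B\to\cS(Y)$ induces a natural map from this sequence for $z$ to this sequence for $z+[\Gamma]$. It multiplies by $\Gamma$ on the first term and adds $\alpha(\Gamma)$ on the others.
\end{lem}

\begin{proof}
The second map comes from $X_B\to Y$. For the first, let $\tau$ run over the semi-algebraic simplices of $\cS(Y)$. The Thom class applied to the Pontryagin--Thom collapse gives a point of $\holim_\tau\cK(\tau^*E)$. The fiberwise fundamental chains give another. This homotopy limit is discrete, and both points are the orientation class. So they are joined by a path, unique up to contractible choice. For a simplex of $\cS_B$, the map $\tau^*E\to X_B$ carries the fundamental chain to the chain swept out by $Z$. Pushing the path forward gives $\cS_B\to\cT_B$.

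For the product, (P2) provides the homotopy in $\cT$ of the fiberwise wedge $E\vee E$ over $\cS(Y)\times\cS(Y)$. This wedge also has two-dimensional fibers. Compatibility with the paths just chosen is therefore automatic, again by discreteness.
\end{proof}

The map in Theorem~\ref{thm:main} is the composite $\cS(Y)=\cS_\cC\to\cP_\cC\to\cP(Y)$.

\section{Curves as targets}\label{sec:curves}

\subsection{Statement and notation}

In this section $X$ is a connected projective curve through $y_0$, with normalization $\widetilde X$. Here $\cZ_1(X)=H_2(X)=\cK(X)$, so the main theorem takes the following form.

\begin{theorem}\label{thm:curves}
The map $\alpha$ induces an isomorphism $H_*(\cS(X))[\pi_0^{-1}]\cong H_*(\cT(X))$.
\end{theorem}

After multiplication by a fixed element, we need only consider maps whose cycle $Z$ has support all of $X$. We do so throughout. Write $\cT(X)_Z$ for the part of $\cT(X)$ over $Z\in H_2(X)$.

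Call $y_0$ and the singular points of $X$ \emph{special}. A point of $X$ is \emph{regular} for $u$ if it is not special, is not the image of a marked point, and $u$ is \'etale over it. The finitely many other points are \emph{critical}. Regularity is an open condition on the pair consisting of map and point.

A \emph{cell} in $X$ is either an open disc without special points, or a wedge of open discs forming a neighborhood of one special point, its \emph{center}. In the first case any point may be chosen as center. Since domains are connected and nonconstant proper holomorphic maps to a disc are onto, we have:
\begin{equation}\label{eq:onto}
\text{each component of the preimage of a cell maps onto one of its discs.}
\end{equation}
Here the image may contain further discs. In particular, each such component meets the fiber over the center.

Let $T\subset X$ be finite and contain the special points. Let $\cS^T_Z$ be the space of decorated stable maps with cycle $Z$ and marked points $x_t$, $t\in T$, where $x_{y_0}$ maps to $y_0$ and the others are unconstrained. Forgetting the others gives a map $\cS_Z^T\to\cS(X)$. Let $\sigma$ be the self-map of $\cS^T_Z$ which attaches a fixed contracted two-pointed curve of genus one at every $x_t$. Call $v\in\cS_Z^T$ \emph{tied} if, for all $t\in T$, the fiber $v^{-1}(t)$ is connected and contains $x_t$.

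\subsection{Connecting the fibers}

\begin{lem}\label{lem:tied}
Let $B$ be a component of $\cS(X)$ and $\xi\in H_k(B)$. There are a cycle $Z$, a compact semi-algebraic family $P\to\cS_Z^T$ of tied maps with $\dim P\le k$, and a class $\xi'\in H_k(P)$, such that for each $n\ge0$ the image of $\sigma^n\xi'$ in $H_k(\cS(X))$ is the product of $\xi$ with an element of $\pi_0$.
\end{lem}

\begin{proof}
\emph{The family.} Fix a tied map $w$ with cycle $[X]$, obtained from $\widetilde X$ by attaching, for each $t$, one contracted curve of genus one to all the preimages of $t$. Let $L$ be the space of ways to add a marked point to $w$. The evaluation map $\ev:L\to X$ has nonempty connected fibers. Let $B_N$ be the space of ways to add marked points $p_1,\dots,p_N$ to a member $u$ of $B$, and put
\[
Q=B_N\times_{X^N}L^N .
\]
A point of $Q$ gives $N$ copies of $w$, each with an added point. Glue the $j$th added point to $p_j$. For each $t$, take a fixed contracted curve of genus one over $t$ and glue it to the points $x_t$ of all the copies. For $t=y_0$ glue it also to the original marked point of $u$. Leave one marked point on it, to be the new $x_t$. This defines $Q\to\cS_Z^T$, where $Z$ is the cycle of $u$ plus $N[X]$.

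Let $Q'\subset Q$ be the set where every component of $u^{-1}(T)$ contains some $p_j$. It parametrizes tied maps. It is also closed. Indeed, let $F$ be a component of $u^{-1}(t)$, and take a small cell about $t$. The component of its preimage containing $F$ persists for nearby maps, and by \eqref{eq:onto} contains a component of their fiber over $t$. At nearby points of $Q'$ it therefore contains some $p_j$ lying over $t$, and such points converge into $F$.

\emph{The class.} Define $s:B\to Q$ by attaching at the marked point of $u$ a fixed contracted sphere carrying the new marked point and all the $p_j$, and by using a fixed point of $L$ over $y_0$. The composite of $s$ with gluing, $\sigma^n$ and forgetting attaches to $u$ a fixed two-pointed map. Its two marked points lie on one connected contracted subcurve, so by (D4) they can be moved onto a three-pointed sphere. The composite is thus homotopic to multiplication by a fixed element.

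It now suffices to show that $H_k(Q')\to H_k(Q)$ is onto for large $N$. We can then take $P$ to be the $k$-skeleton of $Q'$ and $\xi'$ a lift of $s_*\xi$.

\emph{The estimate.} Use coefficients in an arbitrary field $\F$. By \eqref{eq:onto}, the number of components of $u^{-1}(T)$ is bounded on $B$ by some $c$. We prove $H^i(Q,Q')=0$ for $i\le N-c$. By proper base change we may restrict to the fiber $Q_u$ over one $u\in B$. By Lemma~\ref{lem:estimates}(b) it is enough to show
\begin{equation}\label{eq:vanish}
H^i_c(U)=0\quad\text{for }i<N,
\end{equation}
where $U\subset Q_u$ is the set on which no $p_j$ lies in $F$, a given nonempty union of components of $u^{-1}(T)$.

For $S\subset[N]=\{1,\dots,N\}$, let $K_S$ be the space of ways to add points $p_j$, $j\in S$, to $u$ away from $F$. By (D3), each map $K_{S\cup\{j\}}\to K_S$ is a fiber bundle, since the curve does not vary near $F$. Its fiber is the complement of a nonempty closed set in a compact connected manifold. Hence $H_c^0$ of the fiber vanishes with any local coefficients. By induction the forgetful map $q_S:K_{[N]}\to K_S$ has $Rq_{S!}\F$ locally constant and concentrated in degrees $\ge N-|S|$.

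Since $L\to X$ has connected fibers, there is a triangle $\F\to R\,\ev_*\F\to\cL$ with $\cL$ in degrees $\ge1$. The pushforward of $\F$ along the proper map $U\to K_{[N]}$ is $\bigotimes_j\ev_j^*R\,\ev_*\F$, where $\ev_j$ is evaluation at $p_j$. It has a finite filtration with pieces $q_S^*\cL_S$, where $\cL_S=\bigotimes_{j\in S}\ev_j^*\cL$ lies in degrees $\ge|S|$. By the projection formula,
\[
R\Gamma_c(K_{[N]};q_S^*\cL_S)=R\Gamma_c(K_S;\cL_S\otimes Rq_{S!}\F)
\]
lies in degrees $\ge N$. This proves \eqref{eq:vanish}. Finally $(Q,Q')$ is a finite simplicial pair, so vanishing over every field gives vanishing of its integral homology in the same range.
\end{proof}

\subsection{Grids}

A \emph{grid} consists of semi-algebraic graphs $G_1,\dots,G_r\subset X$, away from the special points, with the following properties. They cross transversely at interior points of edges, no three meet, and for each nonempty $J\subset[r]$ the components of $X\setminus\bigcup_{j\in J}G_j$ are cells. To construct one, triangulate $\widetilde X$ with the preimages of the special points inside distinct triangles. Then take generic small perturbations of the $1$-skeleton, any two of which cross on each component of $\widetilde X$.

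Given a grid, choose $T$ disjoint from it, containing the special points and meeting every cell of the complement of the whole grid. Choose thin regular open neighborhoods $V_j$ of $G_j$, with closures missing $T$. Their double intersections are disjoint unions of discs, and their triple intersections are empty. Put $V_J=\bigcup_{j\in J}V_j$. Call the components of $X\setminus\overline V_J$ the \emph{$J$-cells}, and let $R_J(t)$ be the one containing $t$.

For $J\ne\emptyset$, let $\cH_J\subset\cS_Z^T$ be the open set of maps $v$ such that
\begin{itemize}
\item every point of $\overline V_J$ is regular,
\item every $J$-cell has connected preimage,
\item $v(x_t)\in R_J(t)$ for all $t$.
\end{itemize}
Each $I$-cell contains a $J$-cell with the same center when $I\subset J$, so \eqref{eq:onto} gives $\cH_J\subset\cH_I$. The map $\sigma$ preserves each $\cH_J$. Put $\cH=\hocolim_{J\neq\emptyset}\cH_J$.

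\begin{prop}\label{prop:grid}
For $k\le r-2$, the map $\alpha$ induces an isomorphism
\[
\colim_\sigma H_k(\cH)\cong H_k(\cT(X)_Z),
\]
where $\sigma$ acts on the target by a translation.
\end{prop}

The proof takes the next two subsections.

\subsection{Maps which are unramified along a grid}

For an open set $V$ of smooth points, let $\Cov(V)$ be the classifying space of the groupoid of coverings of $V$ with the degrees prescribed by $Z$. By (P1) there is a natural map $\Cov(V)\to\cT^{lf}(V)$, and hence a map
\[
\cH_J\longrightarrow\cE_J:=\Cov(V_J)\times^h_{\cT^{lf}(V_J)}\cT(X)_Z ,
\]
natural in $J$. The formula also defines $\cE_\emptyset=\cT(X)_Z$.

For $J\neq\emptyset$, multiply $\cE_J$ by the contractible space $\prod_tR_J(t)$, recording the images of the marked points. By (P2), $\sigma$ then corresponds to adding a fixed class at each of these points. This is a self-equivalence over $\Cov(V_J)$, natural in $J$. Since $\hocolim_J\prod_tR_J(t)$ is contractible, the induced map on $\cT(X)_Z$ is a constant translation up to homotopy.

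\begin{lem}\label{lem:local}
For $J\ne\emptyset$, the map $\colim_\sigma H_*(\cH_J)\to H_*(\cE_J)$ is an isomorphism.
\end{lem}

\begin{proof}
Choose centers of the $J$-cells, and identify each of their discs conformally with the unit disc, with the center at $0$. For $0<s\le1$ let $\cH_J^s$ be the subspace where all critical points have radius less than $s$. Let $\cH^0_J$ be the subspace where they are all centers.

We first show that $\cH^0_J\to\cH_J$ is a weak equivalence. Given $v$, multiply its restriction over each cell by $s$, and extend the covering of $V_J$ radially over the annuli left uncovered. This makes sense at a singular center, because a map from a nodal curve is holomorphic exactly when it is continuous and its nonconstant components lift holomorphically to $\widetilde X$. The decorations are unchanged. The construction is continuous in $v$ and $s>0$, and shows that each inclusion $\cH_J^s\subset\cH_J$ is a homotopy equivalence.

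Fix the genus. Suppose $v_n\in\cH_J^{s_n}$ with $s_n\to0$, and let $v$ be a limit point in the compact moduli space. Around a point which is not a center, take a small disc whose boundary is regular for $v$. By (D3), its preimage in $\Sigma(v)$ is a union of discs of degree one, as it is for $v_n$. Stability then shows that $v$ is \'etale there. The other two conditions defining $\cH_J$ are locally constant once $\overline V_J$ is regular. So $v\in\cH_J^0$. Thus $\cH_J^0$ is compact and the $\cH_J^s$ form a neighborhood basis for it. It also has a basis of regular neighborhoods, being semi-algebraic. Interleaving the two bases proves the claim.

In the colimit we may assume that the genus over every cell is positive. A point of $\cH_J^0$ is then a covering of $V_J$, extended to a cover of $\widetilde X$ branched only over centers, together with a connected decorated contracted curve over each center. That curve is attached to all the points of the cover lying there. By (D4), the homotopy fiber of $\cH_J^0\to\Cov(V_J)$ on these components is
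\[
\prod_{R}\ \coprod_{h\ge1}BDiff_\partial(\Sigma_{h,n_R}),
\]
where $R$ runs over the $J$-cells and $n_R$ counts attaching points and marked points.

The homotopy fiber of $\cE_J\to\Cov(V_J)$ is a torsor under $\cT(X\setminus V_J)\simeq\prod_R\Omega^\infty MT$. By (P1), applied to the open sets $V_J\cup\overline R$, the map of fibers is a product over $R$. Each factor is, up to translation, a map of the kind in Theorem~\ref{thm:MW}. Every cell contains a point of $T$, so $\sigma$ increases every $h$. In the colimit the map of fibers is therefore a homology isomorphism, and the Serre spectral sequence finishes the proof.
\end{proof}

\subsection{Removing the grid}

\begin{lem}[{cf.\ \cite[Theorem 2.6]{Goo}}]\label{lem:cube}
Let $J\mapsto E_J$ be a contravariant diagram of spaces on the subsets of $[r]$. Suppose that the matching map $E_J\to\holim_{I\subsetneq J}E_I$ is onto on $\pi_0$ for every $J\ne\emptyset$. Then $H_i(E_\emptyset,\hocolim_{J\neq\emptyset}E_J)=0$ for $i<r$.
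\end{lem}

\begin{proof}
In a Reedy fibrant model by simplicial sets, the matching maps are onto in each simplicial degree. So it suffices to treat a diagram of sets with surjective matching maps, and to show that the complex $C_i(E)=\bigoplus_{|J|=i}\Z E_J$ is exact in degrees less than $r$.

We induct on $r$, the case $r=0$ being empty. For $J\subset[r-1]$ put $E'_J=E_{J\cup\{r\}}$ and $E''_J=E_J$, and write $M_J$ for matching objects. The hypothesis says that
\[
E'_J\longrightarrow M_J(E')\times_{M_J(E'')}E''_J
\]
is onto. By induction on $|J|$, the map of diagrams $E'\to E''$ therefore has a section. It also follows that $E'$ has surjective matching maps, since $E''$ does. Now $C(E)$ is the cone of the split surjection $C(E')\to C(E'')$. So $H_iC(E)$ embeds in $H_{i-1}C(E')$, which vanishes for $i<r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:grid}]
By Lemma~\ref{lem:local}, it suffices to check the hypothesis of Lemma~\ref{lem:cube} for the $\cE_J$. We do so over each point $\phi\in\cT(X)_Z$. The fiber of $\cE_J$ is $\Phi(V_J)$, where $\Phi(V)$ denotes the homotopy fiber of $\Cov(V)\to\cT^{lf}(V)$ over the restriction of $\phi$.

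Both $\Cov$ and $\cT^{lf}$ satisfy Mayer--Vietoris for the sets at hand, and there are no triple intersections. A point of $\Phi(V_J)$ thus consists of a point of $\Phi(V_j)$ for each $j\in J$, and a path between the restrictions in $\Phi(V_i\cap V_j)$ for each pair in $J$. The matching map is therefore an equivalence for $|J|\ge3$.

For $|J|=2$ we need $\Phi$ of a disc to be connected. This holds because $\Cov$ of a disc is connected and $\pi_1\cT^{lf}(\mathbb R^2)=\pi_{-1}MT=0$.

For $|J|=1$ we need $\Phi(V_j)\ne\emptyset$. The set $V_j$ has no compact component, so $\pi_0(\Mb\wedge V_j^+)=0$. The components of $\cT^{lf}(V_j)$ are then distinguished by degree, and the trivial covering lies in the required one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curves}}

Fix $k$, a grid with $r=k+2$, and a set $T$ as above. Every component of $\cT(X)$ is carried into some $\cT(X)_Z$ by an element of $\pi_0$, and the translation in Proposition~\ref{prop:grid} is by the class of a contracted curve. That proposition therefore gives surjectivity.

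For injectivity, let $\xi\in H_k(\cS(X))$ satisfy $\alpha_*\xi=0$. We may assume that $\xi$ has a single cycle and genus. Apply Lemma~\ref{lem:tied} with $B$ the compact space of all maps of this cycle and genus. Its proof did not use that $B$ is connected, and the elements of $\pi_0$ it produces are the same on all of $B$. We obtain $P$ and $\xi'$ with $\alpha_*\xi'=0$.

We next perturb the grid slightly, keeping $T$, so that each member of $P$ is regular along some $G_j$. Put $P_0=P$, and let $P_j\subset P_{j-1}$ be the set of maps with a critical point on $G_j$. If $d=\dim P_{j-1}$, then the pairs consisting of a member of $P_{j-1}$ and one of its critical points form a semi-algebraic set of dimension $d$. It projects to the surface $X$. By Hardt triviality, the points with nonempty fiber of dimension $d$ form a finite set, and those with nonempty fiber of dimension $d-1$ form a set of dimension at most one. Choose $G_j$ to miss the first set and to meet the second in finitely many points. Then $\dim P_j<d$. Since $r>k$, we reach $P_r=\emptyset$.

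By compactness, if the $V_j$ are thin enough, the open sets $O_j\subset P$ on which $\overline V_j$ is regular cover $P$. Each $J$-cell has a center in $T$, and the maps in $P$ are tied. So \eqref{eq:onto} shows that $\bigcap_{j\in J}O_j$ maps to $\cH_J$. Hence $P\to\cS_Z^T$ factors up to homotopy through $\cH$. By Proposition~\ref{prop:grid}, $\sigma^n\xi'$ vanishes in $H_k(\cH)$ for large $n$. By Lemma~\ref{lem:tied}, an element of $\pi_0$ annihilates $\xi$. \qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Sheaves on the Chow variety}

Fix $k\ge0$. In this section cochains have coefficients in $\Q/\Z$, so that a map is zero on integral homology exactly when it is zero on cohomology.

For a family $B$, sheafify the three presheaves of complexes
\[
O\longmapsto C^*(\cS_O),\quad C^*(\cT_O),\quad C^*(\cP_O),
\]
defined on semi-algebraic open sets. The maps $\cS_B\to B$ and $X_B\to B$ are proper and semi-algebraic. So each $b$ has a basis of contractible neighborhoods $O$ for which $\cS_b\subset\cS_O$ and $X_b\subset X_O$ are homotopy equivalences. The stalks are therefore the cochains of $\cS_b$, $\cT_b$ and $\cP_b$. In particular all three complexes are pulled back from $\cC$. The hypercohomology of the first and third is the cohomology of $\cS_B$ and of $\cP_B$, since $\cS_O$ and $\cP_O$ are the preimages of $O$ in these spaces.

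Taking relative cochains gives a triangle of complexes of sheaves on $\cC$, in degrees $\ge0$,
\[
\cA'\longrightarrow\cA\longrightarrow\cA'',
\]
for the pairs $(\cP,\cT)$, $(\cP,\cS)$ and $(\cT,\cS)$ respectively. By Lemma~\ref{lem:natural}, a map $\Gamma:B\to\cS(Y)$ gives a morphism from the pullback of this triangle along $z+[\Gamma]$ to its pullback along $z$. We treat $\cA''$ and $\cA'$ in turn.

We will twice use that if countably many constructible sets cover a complex variety, then finitely many of them do.

\subsection{Comparing $\cS$ and $\cT$}

\begin{defi}
An element $u\in\cS(Y)$ \emph{kills} $z\in\cC$ if, for every $i\le k$, multiplication by $u$ induces zero from the kernel and the cokernel of $H_i(\cS_z)\to H_i(\cT_z)$ to the corresponding groups for $z+[u]$.
\end{defi}

If $u$ kills $z$, so does any product having $u$ as a factor. Also $\cS_{z+[u]}$ is then nonempty, by the case $i=0$, so $X_{z+[u]}$ is connected.

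Every $z$ is killed by some $u$. To see this, first multiply by a map whose image is a connected curve $X\supset X_z$. The kernels and cokernels are then finitely generated, so Theorem~\ref{thm:curves} provides an element of $\cS(X)$ which annihilates them. The next lemma makes this uniform.

\begin{lem}\label{lem:uniform}
For each component $B$ of $\cC$ there are a component $A_0$ of $\cS(Y)$ and a closed semi-algebraic set $W\subset B\times A_0$, mapping onto $B$, such that $u$ kills $z$ for all $(z,u)\in W$.
\end{lem}

\begin{proof}
The cohomology sheaves of $\cS$ and of $\cT$ are locally constant along the strata of an algebraic stratification of each component of $\cC$. Indeed, algebraic maps are topologically locally trivial over suitable strata, compatibly with any given stratification of the source \cite[Corollaire 5.1]{Ver}. For $\cT$, apply this to $X_B\to B$. For $\cS$, apply it to the map from the coarse moduli space, and use (D1).

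Let $A$ be a component of $\cS(Y)$. The set of $(z,u)\in B\times A$ such that $u$ kills $z$ is the locus where finitely many maps between kernel and cokernel sheaves vanish. These sheaves are locally constant on the preimages of the strata of an algebraic stratification of $B\times\rho(A)$. We take the strata connected, and then their preimages are connected by (D1). So the locus is the preimage of a constructible set. By Chevalley's theorem its projection to $B$ is constructible.

As $A$ varies, these countably many projections cover $B$. Hence finitely many do. Multiplying the corresponding components together, we find a single component $A$ which contains a killer of every $z\in B$.

By semi-algebraic choice there is a semi-algebraic function $s:B\to A$, possibly discontinuous, such that $s(z)$ kills $z$. Choose a filtration $\emptyset=F_{-1}\subset F_0\subset\dots\subset F_d=B$ by closed semi-algebraic sets, with $F_0\neq\emptyset$ and $s$ continuous on each $F_j\setminus F_{j-1}$. Let $W_j$ be the set of $(z,u)\in B\times A$ such that, for some point $z'\in F_j$ nearest to $z$, the pair $(z',u)$ lies in the closure of the graph of $s|_{F_j}$. Distances refer to a semi-algebraic embedding of $B$ in Euclidean space.

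The set $W_j$ is compact and maps onto $B$. Over $z\in F_j\setminus F_{j-1}$ its only point is $(z,s(z))$. So we may take
\[
W=\{(z,u_0u_1\cdots u_d)\mid (z,u_j)\in W_j\text{ for all }j\}.\qedhere
\]
\end{proof}

\subsection{Comparing $\cT$ and $\cP$}

\begin{lem}\label{lem:fill}
There are a compact connected semi-algebraic set $A$ and a continuous semi-algebraic map $\Gamma:A\to\cS(Y)$ such that, for every $z\in\cC$ with $X_z$ connected,
\[
\HH^i\big(A;(z+[\Gamma])^*\cA'\big)=0\quad\text{for }i\le k.
\]
\end{lem}

\begin{proof}
The images of the members of one component of $\cS(Y)$ fill out a closed subvariety of $Y$. These subvarieties cover $Y$, so finitely many do. Taking a product, we find one component $A_0$ whose members cover $Y$. Let $N=2k+1$ and $A=A_0^N$, and let $\Gamma$ be the product of the coordinates. For the family $z+[\Gamma]$, the set $X_a$ is the union of $X_z$ and the images of the coordinates of $a$. It is connected.

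Triangulate $A$ so that the cohomology sheaves of $X_A\to A$ are locally constant on open simplices, and let $O$ run over the open stars. If $a$ lies in the open simplex with star $O$, then $X_a\to X_O$ is a homology equivalence \cite[Proposition 8.1.4]{KS}. So the hypercohomology in question is the relative cohomology of
\[
\hocolim_O\cT_O\longrightarrow\hocolim_O\cP_O .
\]
Choose a point of $\cT_z$. Adding $\alpha(\Gamma)$ to it gives sections of the principal fibrations $\cT_O\to O$, natural in $O$. Write $X_O/O$ for the quotient by $O\times\{y_0\}$. The sections identify $\cT_O\to\cP_O$ with the product of a component of $\cG(pt)$ and the map
\[
\Omega^\infty(\Mb\wedge X_O/O)\longrightarrow\Omega^\infty(\Mb\wedge Y).
\]

Call a functor $F$ from pointed connected spaces to connective spectra \emph{good} if the cofiber of $\hocolim_OF(X_O/O)\to A_+\wedge F(Y)$ has no homology in degrees $\le k$. We must show that $V\mapsto\Sigma^\infty\Omega^\infty(\Mb\wedge V)$ is good. Good functors are closed under extensions, retracts, homotopy colimits and smash products with connective spectra. Functors with $k$-connected values are good.

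For a $0$-connected spectrum $M$, the Goodwillie tower of $\Sigma^\infty\Omega^\infty M$ has $n$th layer $(M^{\wedge n})_{h\Sigma_n}$, and the map to its $k$th stage has $k$-connected fiber \cite{AK}. Moreover $\Sigma^\infty V^{\wedge n}$ is a natural retract of $\Sigma^\infty_+V^n$. So it suffices to show that $V\mapsto\Sigma^\infty_+V^n$ is good for $1\le n\le k$.

For this functor, the cofiber has the homology of the pair $(A\times Y^n,I_n)$, where
\[
I_n=\{(a,y_1,\dots,y_n)\mid y_i\in X_a\text{ for all }i\}.
\]
Indeed, the fiber powers of $X_A$ have locally constant cohomology on open simplices by the K\"unneth formula, so the two agree over each star. Now project to $Y^n$. Let $A_y\subset A_0$ be the nonempty closed set of maps whose image contains $y$. The fiber of $I_n$ over $(y_1,\dots,y_n)$ is the intersection of the sets $A_0^N\langle A_{y_i}\rangle$ over those $i$ with $y_i\notin X_z$. Unions of such sets are again of the form $A_0^N\langle A'\rangle$. By Lemma~\ref{lem:estimates} and proper base change, $H^i(A\times Y^n,I_n)=0$ for $i\le N-n$, and $N-n\ge k$.
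\end{proof}

\subsection{Conclusion of the proof}

\begin{prop}\label{prop:final}
For each component $B$ of $\cC$ there are $u_1,\dots,u_l\in\cS(Y)$ such that successive multiplication by them is zero on $H_k(\cP_B,\cS_B)$.
\end{prop}

\begin{proof}
Put $l=2k+4$. We choose compact connected sets $A_i$ and maps $\Gamma_i:A_i\to\cS(Y)$ for $1\le i\le l$. Write $A=\prod_iA_i$. On $B\times A$ define
\[
z_i=z+[\Gamma_1]+\dots+[\Gamma_i],
\]
where $z$ is the coordinate in $B$. By connectedness $z_i$ takes values in one component $B_i$ of $\cC$, with $B_0=B$.

For $i=2$, take $A_2$ and $\Gamma_2$ from Lemma~\ref{lem:fill}. For $i\ne2$, apply Lemma~\ref{lem:uniform} to $B_{i-1}$, obtaining $A_0$ and $W$. Put $A_i=A_0^{k+1}$, and let $\Gamma_i$ be the product of the coordinates. Let $D_i\subset B\times A$ be the closed set where $(z_{i-1},a)\in W$ for at least one coordinate $a$ of $A_i$. On $D_i$, the element $\Gamma_i$ kills $z_{i-1}$.

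These sets have the following property.
\begin{quote}
$(*)$ Suppose a closed set $D\subset B\times A$ and a complex $\cL$ in degrees $\ge0$ are both pulled back from $B\times A_1\times\dots\times A_{i-1}$. Then $\HH^k(D;\cL)\to\HH^k(D\cap D_i;\cL)$ is injective.
\end{quote}
To see this, project away the factors $A_i,\dots,A_l$. Since $W$ maps onto $B_{i-1}$, Lemma~\ref{lem:estimates}(a) shows that the fibers of the pair $(D,D\cap D_i)$ have no cohomology in degrees $\le k$. Proper base change gives $(*)$.

Take any class in $H^k(\cP_{B_l},\cS_{B_l})=\HH^k(B_l;\cA)$. Pull it back along $z_l$, and apply the morphisms induced by $\Gamma_l,\Gamma_{l-1},\dots$ in turn. This gives classes $\xi_i\in\HH^k(B\times A;z_i^*\cA)$. We show $\xi_0=0$.

On $D=\bigcap_{i\neq2}D_i$, each of the $2k+2$ elements $\Gamma_3,\dots,\Gamma_l$ is a killer. Relative homology is an extension of a kernel by a cokernel, so two consecutive killers induce zero on the cohomology sheaves of $\cA''$ in degrees $\le k$. Each such pair therefore raises the filtration of $\HH^k(D;-)$ in the hypercohomology spectral sequence. That filtration has $k+1$ steps. Hence the image of $\xi_2$ in $\HH^k(D;z_2^*\cA'')$ vanishes. By $(*)$ for $i=l,\dots,3$, its image in $\HH^k(D_1;z_2^*\cA'')$ vanishes too.

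On $D_1$ the sets $X_{z_1}$ are connected, and $D_1$ is a product with $A_2$. Lemma~\ref{lem:fill} and proper base change give $\HH^k(D_1;z_2^*\cA')=0$. From the triangle, $\xi_2$ vanishes on $D_1$. Then so does $\xi_0$, and $(*)$ for $i=1$ gives $\xi_0=0$.

Finally, restrict to $B\times\{a\}$ for any fixed $a\in A$, and put $u_i=\Gamma_i(a_i)$. Successive multiplication by the $u_i$ is zero on relative cohomology in degree $k$, and so on relative homology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:final}, for all $k$, the map $H_*(\cS(Y))\to H_*(\cP_\cC)$ becomes an isomorphism when $\pi_0$ is inverted. Localization is computed by the telescope along a sequence visiting each component of $\cS(Y)$ infinitely often.

Every effective cycle is a summand of the cycle of an element of $\cS(Y)$. So the sequence is cofinal in the Chow monoid, and the corresponding telescope of $\cC_1(Y)$ is weakly equivalent to $\cZ_1(Y)$ \cite{Fri,FG}. Now $\cP_\cC$ is the homotopy pullback of $\cP(Y)\to\cZ_1(Y)$ to $\cC_1(Y)$, and translations of $\cP(Y)$ are equivalences. The telescope of $\cP_\cC$ is therefore weakly equivalent to $\cP(Y)$.
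\end{proof}

\section{Stable characteristic classes}\label{sec:interpretations}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By definition there is a map of fiber sequences of infinite loop spaces
\[
\xymatrix{
\cG(Y)\ar[r]\ar@{=}[d]&\cP(Y)\ar[r]\ar[d]&\cZ_1(Y)\ar[d]\\
\cG(Y)\ar[r]&\cT(Y)\ar[r]&\cK(Y).
}
\]
Both right-hand horizontal maps are onto on components, since $\Mb$ is connective. The group $\pi_0\cG(Y)=\Z$ is split off by the genus. This gives $\pi_0\cP(Y)=\Z\times L_1H_2(Y)$, and the main theorem in degree zero gives (4).

On base components the two rows are fibrations with the same connected fiber. So $\cP(Y)_0\to\cT(Y)_0$ is a weak equivalence exactly when $\cZ_1(Y)_0\to\cK(Y)_0$ is. For connected loop spaces, weak equivalences are the same as homology equivalences. The same statements hold rationally, which proves (3).

Rationally $MT$ is $\bigvee_{i\ge-1}\Sigma^{2i}H\Q$, and $\Mb$ is the part with $i\ge0$. The bottom row splits rationally, and hence so does the top row. This identifies $\pi_k\cP(Y)\otimes\Q$ with the vector space in (1), and the Milnor--Moore theorem gives (1).

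The ring $H^*(\cT(Y)_0;\Q)$ is freely generated by the tautological classes of positive degree. They are primitive, and so unchanged by translation. By the main theorem, a polynomial in them vanishes on every component of $\cS(Y)$ exactly when it vanishes on $\cP(Y)_0$. For an infinite loop map, the kernel on rational cohomology is generated by the primitive classes which annihilate the image on homotopy groups. Here that image consists of all the summands with $i\ge0$, together with the image of the cycle map in the summand $i=-1$. This is (2).
\end{proof}

\end{document}
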